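# Moduli spaces of rank two sheaves on projective space are connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonempty Gieseker–Maruyama moduli space of semistable rank two sheaves on $\mathbb P^n$ is connected, and even rationally chain connected. This holds for all $n$, all Chern classes and all characteristics. It extends Hartshorne's connectedness theorem from rank one to rank two, and answers a question of Jardim, Markushevich and Tikhomirov. We also prove that every moduli space of semistable one-dimensional sheaves on $\mathbb P^n_{\mathbb C}$ is connected. Both proofs rest on degeneration by homotheties.

## 1. Introduction

Let $k$ be an algebraically closed field and $n\ge2$. Write $M_n(P)$ for the projective moduli scheme of Gieseker semistable sheaves on $\mathbb P^n$ with Hilbert polynomial $P$ [HL, La]. For rank two sheaves on $\mathbb P^3$ we also write $M(c_1,c_2,c_3)$.

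### Known results

In rank one these spaces are Hilbert schemes, and they are connected by Hartshorne's theorem [Ha]. Pardue [Pa] extended that theorem to Quot schemes of sums of line bundles. On $\mathbb P^2_{\mathbb C}$ the moduli spaces are irreducible [DL, LP].

On $\mathbb P^3$, the rank two spaces can have arbitrarily many irreducible components. Jardim, Markushevich and Tikhomirov [JMT] asked whether $M(0,c_2,0)$ is connected. The question for arbitrary rank two moduli spaces is recorded as open in [AJT]. To my knowledge, the results so far, all over $\mathbb C$, cover the following cases.

- $M(0,2,0)$, and a union of seven components of $M(0,3,0)$ [JMT].
- $M(-1,2,c_3)$ for $c_3=0,2,4$ [AJT].
- The spaces with maximal $c_3$ [OS, Sch].
- Spaces with $c_1=c_2=0$ [GJ].
- $M(-1,c_2,c_2^2-2)$, in September 2026 [AJO].
- $M(-1,1,c_3)$ for all $c_3$, in November 2026 [ABJR].

For one-dimensional sheaves on $\mathbb P^3$, the descriptions I know concern degree at most four [FT, CCM, JMaT].

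### New results

Polynomials are ordered by their values at large integers. A *path* is a flat family of coherent sheaves on $\mathbb P^n$ parametrized by a nonempty open subset of $\mathbb P^1$. Two sheaves are *linked* in a class $\mathcal S$ if they are joined by a finite chain of paths all of whose fibres belong to $\mathcal S$.

**Theorem A.** *Any two semistable rank two sheaves on $\mathbb P^n$ with the same Hilbert polynomial $P$ are linked through semistable sheaves. In particular $M_n(P)$, if nonempty, is connected and rationally chain connected.*

The main step is a statement about extensions. If $p$ is the Hilbert polynomial of a rank one torsion-free sheaf, let $\Lambda_p$ be the twisted lexicographic ideal sheaf with that polynomial (see §§3–4).

**Theorem B.** *Let $p>q$ be Hilbert polynomials of rank one torsion-free sheaves. Let $\mathcal X_{p,q}$ be the class of sheaves $E$ that fit into a non-split sequence*
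$$0\to L'\to E\to L\to0$$
*with $L,L'$ torsion-free, $P_L=p$ and $P_{L'}=q$. Any two members of $\mathcal X_{p,q}$ are linked in $\mathcal X_{p,q}$. This class is nonempty if and only if $\operatorname{Ext}^1(\Lambda_p,\Lambda_q)\neq0$.*

The same degenerations apply to torsion sheaves.

**Theorem C.** *Let $\deg P=s$ with $1\le s\le n-2$, and fix a linear subspace $\mathbb P^{s+1}\subset\mathbb P^n$. Every connected component of $M_n(P)$ meets the image of $M_{s+1}(P)$. In particular, over $\mathbb C$, the space $M_n(dm+\chi)$ is connected for all $n\ge 2$, $d\ge1$ and $\chi\in\mathbb Z$.*

Torsion-free sheaves of rank at least three are not treated here.

### Method

Perrin [Pe, §3], building on Ellingsrud and Strømme [ES], deforms a rank two bundle on $\mathbb P^3$ "by homothety", from a point towards a plane. The limit is a sheaf whose singularities lie in that plane. He uses this to construct boundary components of the instanton space.

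For an arbitrary semistable sheaf such a limit need not be semistable. We therefore apply homotheties to the two rank one terms of a non-split extension, where no stability condition is imposed. We alternate them with a module version of the distractions of Hartshorne and Pardue. This proves Theorem B.

To deduce Theorem A, we first link two semistable sheaves through possibly unstable ones. Langton's elementary modifications [Lt] turn a path entering the worst Harder–Narasimhan stratum into a path entering some $\mathcal X_{p,q}$. Theorem B then gives a detour around that stratum. No smoothness or dimension estimate is needed.

## 2. Conventions

Put $S=k[x_0,\dots,x_n]$, $G=GL_{n+1}$ and $H=\{x_0=0\}$. Let $T\subset G$ be the diagonal torus, and let $B$ be the stabilizer of the flag $\langle x_0\rangle\subset\langle x_0,x_1\rangle\subset\cdots$. Points are closed unless called generic.

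The *chain classes* of a projective scheme $X$ are the classes of the equivalence relation generated by lying on the image of a morphism $\mathbb P^1\to X$.

A subset of a projective $G$-scheme is *orbit-closed* if it is a union of closed $G$-stable subsets. This property is preserved by intersections, and by images and preimages under equivariant morphisms of projective $G$-schemes. We use two standard facts.

**(F1)** *Chain classes are orbit-closed.* Two points of an orbit are joined by the image of a line in the space of matrices. These rational curves have bounded degree, and they specialize to connected unions of rational curves [Ko, II.2]. So each orbit closure lies in one chain class.

**(F2)** *Let $\Gamma=T$ or $B$. A nonempty orbit-closed set $\mathcal C$ contains a $\Gamma$-fixed point. If $f$ is an equivariant morphism of projective $G$-schemes, every $\Gamma$-fixed point of $f(\mathcal C)$ is the image of a $\Gamma$-fixed point of $\mathcal C$.* This is Borel's fixed point theorem, applied to a closed $G$-stable subset of $\mathcal C$ or to its intersection with a fibre of $f$.

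## 3. Distractions and homotheties

In this section $n\geq1$. The symbol $\mathrm{Hilb}$ denotes a nonempty Hilbert scheme of subschemes $Z\subsetneq\mathbb P^n$ with fixed Hilbert polynomial. We represent its points by homogeneous ideals. The $T$-fixed points are those defined by monomial ideals.

### 3.1. Distraction of modules

Choose two different variables $x=x_i$ and $y=x_j$. Let $S'$ be the polynomial ring in the variables other than $x$. A *weighted module* is a finitely generated graded $S$-module with a decomposition $N=\bigoplus_{a\in\mathbb Z}N^{(a)}$ into graded $S'$-submodules such that $xN^{(a)}\subset N^{(a+1)}$.

Given a sequence $c=(c_a)_{a\in\mathbb Z}$ in $k$, define an $S[t]$-module $D_cN$ as follows. As an $S'[t]$-module it is $N\otimes_k k[t]$, and $x$ acts by
$$x*v=xv+tc_a\,yv\qquad(v\in N^{(a)}).$$
This module is graded, with $\deg t=0$. It is flat over $k[t]$, and its fibre at $t=0$ is $N$. It is generated by any bihomogeneous generators of $N$. The functor $D_c$ is exact. Shifting the weights of $N$ by $e$ replaces $c$ by the sequence $c[e]$, where $c[e]_a=c_{a+e}$.

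Weight $S$ by the degree in $x$. The map $S[t]\to D_cS$, $f\mapsto f*1$, is an isomorphism, since for $u\in S'$ it sends
$$(x-tc_0y)\cdots(x-tc_{a-1}y)\,u\longmapsto x^au.$$
For a monomial ideal $I$, the submodule $D_cI\subset D_cS$ is therefore a family of ideals with flat quotient. Its fibre at $t$ is $I^{tc}$, where
$$I^c=\operatorname{span}\{(x-c_0y)\cdots(x-c_{a-1}y)\,u:\ u\in S'\text{ a monomial},\ x^au\in I\}.$$
We call $I^c$ a *distraction* of $I$. The definition gives
$$(x_lI)^c=x_lI^c\quad(l\ne i),\qquad (xI)^c=(x-c_0y)\,I^{c[1]}.\tag{1}$$
If $I$ contains a variable $x_l$, it also gives the following.

- **(a)** If $l\ne i,j$, then $I^c$ is the corresponding distraction inside the hyperplane $\{x_l=0\}$.
- **(b)** If $l=j$, then $I^c=I$.
- **(c)** If $l=i$, then $I^c$ is the image of $I$ under the substitution $x\mapsto x-c_0y$.

**Definition.** A subset $\mathcal C\subset\mathrm{Hilb}$ is *admissible* if it is nonempty, orbit-closed, and contains every distraction of each of its monomial points, for all choices of $i,j,c$.

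### 3.2. The homothety lemma

**Lemma 1.** *Suppose that $\mathrm{Hilb}$ parametrizes subschemes of codimension at least two. Then every admissible $\mathcal C\subset\mathrm{Hilb}$ contains a subscheme of $H$.*

*Proof.* Fix $d\gg0$ so that, for all saturated $I\in\mathrm{Hilb}$, the space $I_d$ generates the ideal sheaf, and $I\mapsto I_d$ embeds $\mathrm{Hilb}$ in a Grassmannian. Let $\rho(I)$ be the dimension of the image $I_d|_H$ of $I_d$ in $H^0(\mathcal O_H(d))$.

The sets $\{\rho\le r\}$ are closed and $T$-stable. Passing to a fixed point in the closure of a $T$-orbit, we see that the minimum of $\rho$ on $\mathcal C$ is attained at a saturated monomial ideal $I$. Suppose that $x_0\notin I$. We derive a contradiction in two steps.

*Step 1. There is $J\in\mathcal C$ with $\rho(J)=\rho(I)$ which has a zero $z\notin H$.*

If $I$ has such a zero, take $J=I$. Otherwise, the proper saturated ideal $(I:x_0)\supset I$ has a zero, necessarily of the form $(0:z_1:\dots:z_n)$. Choose $j$ with $z_j\ne0$. Let $J=I^c$ with $x=x_0$, $y=x_j$, $c_0=0$ and $c_1=1$. Since $c_0=0$, we have $J_d|_H=I_d|_H$.

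The ideal $J$ vanishes at $z=(z_j:z_1:\dots:z_n)$. Indeed, consider its generator coming from $x_0^au\in I$. If $a\le1$, then $u\in(I:x_0)$, so $u(z)=0$. If $a\ge2$, the generator is divisible by $x_0-x_j$.

*Step 2. A homothety decreases $\rho$.*

Since $V(J)$ does not contain $H$, there are $f\in J_d$ and $w\in H$ with $f(w)\ne0$. Choose a third point $o$ on the line through $z$ and $w$. Then $o\notin H$. Take coordinates $x_0,x_1',\dots,x_n'$ with $x_l'(o)=0$ for all $l\ge1$.

Apply the homotheties $x_0\mapsto t^{-1}x_0$, $x'_l\mapsto x'_l$, which have centre $o$ and fix $H$ pointwise. Let $J'$ be the limit of $J$ as $t\to0$. It lies in $\mathcal C$, since $\mathcal C$ is orbit-closed.

The space $J'_d$ is spanned by the parts of highest $x_0$-degree of the elements of $J_d$. Consequently
$$J'_d|_H=\bigl(J_d\cap k[x_1',\dots,x_n']\bigr)\big|_H\subset J_d|_H.$$
A form in this intersection defines a cone with vertex $o$ passing through $z$, so it vanishes at $w$. Hence $f|_H\notin J'_d|_H$. This gives $\rho(J')<\rho(J)$, contradicting minimality. ∎

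### 3.3. A distinguished admissible set

**Proposition 2.** *There is a closed admissible subset $\Phi\subset\mathrm{Hilb}$ which meets every admissible subset and has exactly one $B$-fixed point.*

*Proof.* We use induction on $n$ and, for fixed $n$, on the degree $\delta$ of the divisorial part of the subschemes. This degree is determined by the Hilbert polynomial. If the subschemes are empty, $\mathrm{Hilb}$ is a point and there is nothing to prove.

*Case $\delta>0$.* Let $\varphi(m)$ be the Hilbert polynomial of the ideals, and let $\mathrm{Hilb}'$ parametrize ideals with polynomial $\varphi(m+1)$. Multiplication by a linear form defines an equivariant morphism
$$\mu:|\mathcal O(1)|\times\mathrm{Hilb}'\to\mathrm{Hilb},\qquad(\ell,I')\mapsto\ell I'.$$
Every monomial point of $\mathrm{Hilb}$ is divisible by a variable, so it lies in the image. Take $\Phi'\subset\mathrm{Hilb}'$ by induction and put $\Phi=\mu(|\mathcal O(1)|\times\Phi')$. This set is closed and $G$-stable.

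By (F2), a monomial point of $\Phi$ has the form $x_lI'$ with $I'\in\Phi'$ monomial. By (1), its distractions lie in $\Phi$. Again by (F2), the only $B$-fixed point of $\Phi$ is $x_0$ times that of $\Phi'$.

Now let $\mathcal C$ be admissible and put $\mathcal C'=\mathrm{pr}_2(\mu^{-1}\mathcal C)$. This set is orbit-closed, and it is nonempty because $\mathcal C$ contains a monomial point. If $I'\in\mathcal C'$ is monomial, then $x_lI'\in\mathcal C$ for some $l$, by (F2). Formula (1) shows that all distractions of $I'$ lie in $\mathcal C'$. So $\mathcal C'$ is admissible and meets $\Phi'$. Therefore $\mathcal C$ meets $\Phi$.

*Case $\delta=0$, with nonempty subschemes.* Here $n\ge2$. Let $\mathrm{Hilb}(H)\subset\mathrm{Hilb}$ parametrize the subschemes of $H$. It is nonempty by Lemma 1, applied to $\mathcal C=\mathrm{Hilb}$. Take $\Phi_H\subset\mathrm{Hilb}(H)$ by induction.

Since $\Phi_H$ is invariant under $\operatorname{Aut}(H)$, it determines a set $\Phi_{H'}$ for every hyperplane $H'$. The pairs $(H',Z)$ with $Z\in\Phi_{H'}$ form a closed $G$-stable subset of $|\mathcal O(1)|\times\mathrm{Hilb}$. Let $\Phi$ be its image in $\mathrm{Hilb}$.

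By (F2), a monomial point of $\Phi$ lies in $\Phi_{H'}$ for a coordinate hyperplane $H'$. By (a)–(c), its distractions lie in $\Phi$. Similarly, a $B$-fixed point of $\Phi$ lies in $\Phi_H$, because $H$ is the only $B$-fixed hyperplane. It is therefore unique.

Finally, let $\mathcal C$ be admissible. Then $\mathcal C\cap\mathrm{Hilb}(H)$ is nonempty by Lemma 1, and it is admissible in $\mathrm{Hilb}(H)$ by (a). So it meets $\Phi_H\subset\Phi$. ∎

The $B$-fixed point of $\Phi$ is built recursively by multiplying by the first variable or adjoining it. It is the usual lexicographic point.

By (F2), every admissible set contains this point. Every chain class of $\mathrm{Hilb}$ is admissible, by (F1) and the families $I^{tc}$. So $\mathrm{Hilb}$ has only one chain class, which is Hartshorne's theorem. We need the stronger Proposition 2 in order to move two ideals at once.

## 4. Non-split extensions: proof of Theorem B

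A rank one torsion-free sheaf with Hilbert polynomial $p$ is uniquely of the form $\mathcal I_Z(a)$ with $\operatorname{codim}Z\ge2$, and $p$ determines $a$. These sheaves are thus parametrized by a Hilbert scheme $R_p$. Let $\Phi_p\subset R_p$ be the set given by Proposition 2, and let $\Lambda_p$ be the sheaf corresponding to its $B$-fixed point.

Fix $p>q$ and put $W=R_p\times R_q$. For every $(L,L')\in W$ we have
$$\operatorname{Hom}(L,L')=0,\tag{2}$$
since a nonzero map would be injective and would force $p\le q$.

Let $\mathcal L,\mathcal L'$ be the universal sheaves on $\mathbb P^n\times W$. They are flat over $W$, so $\mathcal L$ has a finite locally free resolution which remains a resolution after base change. Hence
$$K=R\,\mathrm{pr}_{W*}R\mathcal Hom(\mathcal L,\mathcal L')$$
is a perfect complex whose formation commutes with base change. By (2), it is locally represented by a complex of vector bundles in degrees $\ge1$.

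Put $\mathcal Q=\mathcal H^{-1}(K^\vee)$. Since $K^\vee$ has no cohomology in degrees above $-1$, for every $f:U\to W$ and every line bundle $\mathcal M$ on $U$ we get a natural isomorphism
$$\operatorname{Ext}^1_{\mathbb P^n\times U}(\mathcal L_U,\mathcal L'_U\otimes\mathcal M)\cong\operatorname{Hom}_U(f^*\mathcal Q,\mathcal M).\tag{3}$$
This has three consequences.

1. The $G$-stable set $Y=\{(L,L'):\operatorname{Ext}^1(L,L')\ne0\}$ equals $\operatorname{Supp}\mathcal Q$. In particular it is closed.
2. In a family of extensions over $U$, being non-split is an open condition. It says that the corresponding map $f^*\mathcal Q\to\mathcal M$ is surjective at the given point.
3. The scheme $X=\operatorname{Proj}\operatorname{Sym}\mathcal Q$ carries a flat family of non-split extensions. Its fibre over $(L,L')$ is the projective space of lines in $\operatorname{Ext}^1(L,L')$. The middle terms in this family are exactly the members of $\mathcal X_{p,q}$.

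The openness statement depends on (2), and it is what makes the next lemma work.

**Lemma 3.** *Let $(I,J)\in Y$ be a pair of monomial ideals, and fix variables $x\ne y$. There is an integer $e$ such that, for every $c$, the pair $(I^c,J^{c[e]})$ lies in $Y$, in the same chain class of $Y$ as $(I,J)$.*

*Proof.* Write $L=\tilde I(a)$ and $L'=\tilde J(b)$, and choose a non-split extension of $L$ by $L'$. For $m\gg0$, taking sections in all degrees $\ge m$ gives an extension of graded modules, of $N=I(a)_{\ge m}$ by $N'=J(b)_{\ge m}$.

Both modules are weighted by the degree in $x$. The class of this extension in $\operatorname{Ext}^1_S(N,N')_0$ is therefore a finite sum of classes of pure weight. Sheafification is additive on extension classes, so one of these summands has nonzero image in $\operatorname{Ext}^1(L,L')$. After shifting the weights of $N'$ by a suitable integer $e$, that summand is represented by an exact sequence of weighted modules
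$$0\to N'\to N''\to N\to0$$
whose sheafification is non-split.

Apply $D_c$ and sheafify. We obtain a family of extensions over the morphism
$$\mathbb A^1\to W,\qquad t\mapsto(I^{tc},J^{t\,c[e]}).$$
It is non-split at $t=0$, hence for general $t$. Since $Y$ is closed, the extended morphism $\mathbb P^1\to W$ has image in $Y$. Now take $t=1$. ∎

**Proposition 4.** *If $Y$ is nonempty, it consists of a single chain class and contains $(\Lambda_p,\Lambda_q)$.*

*Proof.* Let $\mathcal Y$ be a chain class of $Y$. It is orbit-closed by (F1).

First, $\mathrm{pr}_1(\mathcal Y)$ is admissible. Indeed, a monomial point $I$ in it lifts to a monomial pair $(I,J)\in\mathcal Y$ by (F2), and Lemma 3 gives $I^c\in\mathrm{pr}_1(\mathcal Y)$. By Proposition 2, the orbit-closed set
$$\mathcal Y_1=\mathcal Y\cap(\Phi_p\times R_q)$$
is nonempty.

Next, $\mathrm{pr}_2(\mathcal Y_1)$ is admissible. A monomial point $J$ in it lifts to a monomial pair $(I,J)\in\mathcal Y_1$. By Lemma 3, $(I^{c[-e]},J^c)\in\mathcal Y$ for every $c$. This pair lies in $\mathcal Y_1$ because $\Phi_p$ is admissible.

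By Proposition 2 again, $\mathcal Y$ meets $\Phi_p\times\Phi_q$. By (F2), the intersection contains a $B$-fixed point, which must be $(\Lambda_p,\Lambda_q)$. So all chain classes share a point. ∎

*Proof of Theorem B.* The last assertion follows from Proposition 4. For the first, it suffices to show that $X$ has at most one chain class.

The fibres of $X$ over points of $Y$ are projective spaces. Every morphism $f:\mathbb P^1\to Y$ lifts to $X$: the sheaf $f^*\mathcal Q$ has full support, so it has a line bundle quotient. Chains of rational curves in $Y$ can therefore be lifted and joined up inside the fibres. Proposition 4 finishes the proof. ∎

## 5. Proof of Theorem A

Fix the Hilbert polynomial $P$ of some rank two torsion-free sheaf. Let $\mathcal S$ be the class of all torsion-free sheaves with polynomial $P$.

### 5.1. Linking without stability

**Lemma 5.** *Any two members of $\mathcal S$ are linked in $\mathcal S$.*

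This can be deduced from [Pa], but there is a short direct argument.

*Proof.* Scaling an extension class links the middle term of an extension to the direct sum of its ends. Each $E\in\mathcal S$ has a saturated rank one subsheaf, so $E$ is linked to a sum $L_1\oplus L_2$ of rank one torsion-free sheaves. For any $a\gg0$ we can embed both in $\mathcal O(a)$.

Suppose that $L_1\ne\mathcal O(a)$. Choose a point where the stalks differ, and choose $g\in G$ such that $gL_2=\mathcal O(a)$ near that point. The sheaves $L_2$ and $gL_2$ are linked along a line of matrices. The sequence
$$0\to L_1\cap gL_2\to L_1\oplus gL_2\to L_1+gL_2\to0$$
then links $E$ to $(L_1+gL_2)\oplus(L_1\cap gL_2)$. The first summand strictly contains $L_1$.

By the ascending chain condition, repeating this links $E$ to $\mathcal O(a)\oplus L$ for some rank one torsion-free $L$. Given two members of $\mathcal S$, use the same $a$ for both. The two resulting sheaves $L$ have the same Hilbert polynomial, so they are linked by Hartshorne's theorem (§3.3). ∎

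### 5.2. The Harder–Narasimhan strata

For $E\in\mathcal S$, let $h(E)$ be the maximum of $P/2$ and the Hilbert polynomials of the rank one subsheaves of $E$. Then $E$ is semistable exactly when $h(E)=P/2$. If $h(E)=p>P/2$, the Harder–Narasimhan filtration is a sequence
$$0\to L\to E\to L'\to0,\qquad P_L=p,\quad P_{L'}=q:=P-p<p,\tag{4}$$
with $L$ and $L'$ torsion-free. We use two standard results.

- **Semicontinuity.** Along a path in $\mathcal S$, the function $h$ is constant outside a finite set, where it can only be larger. This follows from the relative Harder–Narasimhan filtration and the properness of Quot schemes [HL, §2.3].
- **Boundedness.** Torsion-free sheaves with fixed Hilbert polynomial and with maximal slope bounded above form a bounded family ([HL, Theorem 3.3.7], and [La] in arbitrary characteristic). Thus $h$ takes only finitely many values below any given one of its values.

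We can therefore list the values of $h$ that exceed $p_0:=P/2$ as $p_1<p_2<\cdots$. Put
$$\mathcal S_i=\{E\in\mathcal S:h(E)\le p_i\}.$$
Then $\mathcal S_0$ is the class of semistable sheaves, and every finite chain of paths in $\mathcal S$ lies in some $\mathcal S_i$.

In the next two lemmas, $i\ge1$, $p=p_i$ and $q=P-p$. Note that the extensions in $\mathcal X_{p,q}$ go in the direction opposite to (4).

**Lemma 6.** *We have $\mathcal X_{p,q}\subset\mathcal S_{i-1}$.*

*Proof.* Let $0\to L'\to E\to L\to0$ be non-split, and let $A\subset E$ have rank one. If $A\to L$ is zero, then $P_A\le q<p$. Otherwise $A\to L$ is injective. It is not surjective, since the sequence does not split, so again $P_A<p$. ∎

**Lemma 7.** *Suppose that $E\in\mathcal S_{i-1}$ is linked in $\mathcal S_i$ to a sheaf with $h=p$. Then $E$ is linked in $\mathcal S_{i-1}$ to a member of $\mathcal X_{p,q}$.*

*Proof.* In the given chain, take the first path $\mathcal E$ that has a fibre with $h=p$, and let $U$ be its base. Some fibre of $\mathcal E$ is linked to $E$ in $\mathcal S_{i-1}$. By semicontinuity, only finitely many fibres have $h=p$. Delete all but one of the corresponding points from $U$. Call the remaining point $0$, and let $t$ be a local coordinate there.

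By Lemma 6, it suffices to modify $\mathcal E$ over $0$ so that its central fibre lies in $\mathcal X_{p,q}$. We follow Langton's procedure [Lt].

Let $0\to L\to\mathcal E_0\to L'\to0$ be the sequence (4). Put $\mathcal E^0=\mathcal E$ and $\mathcal E^1=\ker(\mathcal E^0\to L')$. The sheaf $\mathcal E^1$ is flat over $U$ and agrees with $\mathcal E$ away from $0$. The inclusions $t\mathcal E^1\subset t\mathcal E^0\subset\mathcal E^1$ give an exact sequence
$$0\to L'\to(\mathcal E^1)_0\to L\to0.$$
If it is non-split, we are done. Otherwise choose a retraction $(\mathcal E^1)_0\to L'$, whose kernel is isomorphic to $L$. Put $\mathcal E^2=\ker(\mathcal E^1\to L')$ and repeat.

Suppose that this never stops. Then $\mathcal E^r/\mathcal E^{r+1}\cong L'$ for all $r$. Because we chose retractions, multiplication by $t$ induces isomorphisms
$$\mathcal E^r/\mathcal E^{r+1}\xrightarrow{\ \sim\ }\mathcal E^{r+1}/\mathcal E^{r+2}.$$
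Fix $N\geq 1$ and put $\mathcal F=\mathcal E/\mathcal E^N$. It follows that $t^r\mathcal F=\mathcal E^r/\mathcal E^N$ for $r\le N$, and that $t^r$ maps $\mathcal F/t\mathcal F$ isomorphically onto $t^r\mathcal F/t^{r+1}\mathcal F$ for $r<N$. By the local flatness criterion, $\mathcal F$ is flat over $k[t]/(t^N)$, with fibre $L'$.

So the relative Quot scheme of quotients of $\mathcal E$ with polynomial $q$ has a section over every infinitesimal neighbourhood of $0$. Its scheme-theoretic image in $U$ therefore cannot be a finite subscheme. Being proper over $U$, the Quot scheme surjects onto $U$. Then every fibre of $\mathcal E$ has a subsheaf with polynomial $p$. This contradicts $h<p$ away from $0$. ∎

### 5.3. Conclusion

Theorem A is the case $j=0$ of the following statement. The assertion about $M_n(P)$ follows because a path of semistable sheaves defines a morphism $U\to M_n(P)$, which extends to $\mathbb P^1$.

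**Theorem 8.** *For every $j\ge0$, any two members $E,E'$ of $\mathcal S_j$ are linked in $\mathcal S_j$.*

*Proof.* By Lemma 5 they are linked in some $\mathcal S_i$. Take the least such $i\ge j$, and suppose that $i>j$. Put $p=p_i$ and $q=P-p$.

By minimality, a chain from $E$ to $E'$ in $\mathcal S_i$ has a fibre with $h=p$. By Lemma 7, each of $E$ and $E'$ is linked in $\mathcal S_{i-1}$ to a member of $\mathcal X_{p,q}$. By Theorem B, these two members are linked in $\mathcal X_{p,q}$, which is contained in $\mathcal S_{i-1}$ by Lemma 6. So $E$ and $E'$ are linked in $\mathcal S_{i-1}$, a contradiction. ∎

The slope-semistable members of $\mathcal S$ form one of the classes $\mathcal S_j$, so they too are all linked through slope-semistable sheaves. The proof also reduces the existence of semistable sheaves to one computation with monomial ideals.

**Corollary 9.** *Let $P$ be the Hilbert polynomial of a rank two torsion-free sheaf. Let $p$ be the least polynomial greater than $P/2$ such that $p$ and $q=P-p$ are Hilbert polynomials of rank one torsion-free sheaves. Then*
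$$M_n(P)\ne\emptyset\iff\operatorname{Ext}^1(\Lambda_p,\Lambda_q)\ne0.$$

*Proof.* Such polynomials exist by the proof of Lemma 5, and the least one is $p_1$. A non-split extension of $\Lambda_p$ by $\Lambda_q$ is semistable by Lemma 6.

Conversely, a semistable sheaf is linked in $\mathcal S_1$ to $\Lambda_p\oplus\Lambda_q$ by Theorem 8. Hence $\mathcal X_{p,q}\ne\emptyset$ by Lemma 7, and Theorem B applies. ∎

## 6. Torsion sheaves: proof of Theorem C

For a point $o\notin H$, the projection $\pi:\mathbb P^n\setminus\{o\}\to H$ is the total space of $\mathcal O_H(1)$. A coherent sheaf $F$ whose support avoids $o$ is equivalent to a pair $(V,\theta)$. Here $V=\pi_*F$ is coherent on $H$, and $\theta:V\to V(1)$ is multiplication by $x_0$.

This correspondence preserves Hilbert polynomials, purity and flatness in families. Subsheaves of $F$ correspond to $\theta$-invariant subsheaves of $V$. Homotheties with centre $o$ rescale $\theta$, and their limit is $(V,0)$. We must reach a situation in which this limit is semistable.

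Let $K$ be a connected component of $M_n(P)$.

**Step 1. A graded sheaf in $K$.** By Borel's theorem, $K$ contains the class of a polystable sheaf $F$ with $g^*F\cong F$ for all $g\in B$. The complement of $H$ is a dense $B$-orbit, so $\operatorname{Supp}F\subset H$ as a set. Let $(V,\theta)$ be the pair attached to $F$ and $o=(1:0:\dots:0)$.

Choose $\lambda\in k^*$ whose order, possibly infinite, exceeds the multiplicity of $V$. Invariance under homotheties gives an automorphism $f$ of $V$ with $f\theta=\lambda\theta f$. Decompose $V$ into the generalized eigensheaves of $f$. Their number is at most the multiplicity of $V$.

The map $\theta$ sends the summand with eigenvalue $\alpha$ into the twist of the summand with eigenvalue $\lambda\alpha$. By the choice of $\lambda$, the eigenvalues contain no full cycle $\alpha,\lambda\alpha,\lambda^2\alpha,\dots$. We can therefore number the summands so that
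$$V=V_1\oplus\dots\oplus V_N,\qquad\theta(V_a)\subset V_{a+1}(1),\qquad V_{N+1}=0.$$

**Step 2. Distraction.** Choose distinct $c_1,\dots,c_N\in k$. Choose a linear form $y$ in $x_1,\dots,x_n$ that does not vanish identically on any component of $\operatorname{Supp}V$. The maps
$$\theta_t=\theta+t\,y\bigoplus_a c_a\,\mathrm{id}_{V_a}$$
define a flat family $F_t$ with $F_0=F$. Semistability is open, so we can fix $t\ne0$ with $F_t$ semistable. Its class lies in $K$.

The map $\theta_t$ is triangular, so $\prod_a(x_0-tc_ay)$ annihilates $F_t$. Let $Z$ be the scheme-theoretic support of $F_t$. It has pure dimension $s$ and is finite over $\operatorname{Supp}V$. Hence $y$ is nonzero at each generic point of $Z$, and at such a point all but one of the factors $x_0-tc_ay$ are units. So near each of its generic points, $Z$ is a subscheme of one of the hyperplanes $H_a=\{x_0=tc_ay\}$.

**Step 3. Homothety from a new centre.** Choose $o'$ outside $H$ and all the $H_a$, such that the projection $\pi'$ from $o'$ to $H$ gives distinct components of $Z$ distinct images. This is possible: for components $Z_1\ne Z_2$, pick $z\in Z_1\setminus Z_2$ and require $o'$ to avoid the join of $z$ and $Z_2$. That join has dimension at most $s+1<n$.

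Each generic point of $Z$ is then the only point of $Z$ above its image. Also, $\pi'$ maps each $H_a$ isomorphically onto $H$. By Step 2, the map $\mathcal O_H\to\pi'_*\mathcal O_Z$ is therefore surjective at every generic point of $\pi'(Z)$.

Let $(V',\theta')$ be the pair attached to $F_t$ and $o'$. Let $A\subset V'$ be a subsheaf whose quotient is pure of dimension $s$. By the surjectivity just proved, the map $A\to(V'/A)(1)$ induced by $\theta'$ vanishes at the generic points of $\pi'(Z)$. By purity it is zero. So $A$ comes from a subsheaf of $F_t$ with the same Hilbert polynomial. It follows that $V'$ is a semistable sheaf on $H$.

The pairs $(V',u\theta')$, for $u\in\mathbb A^1$, now form a flat family of semistable sheaves joining $F_t$ to $V'$. Thus $K$ meets the image of $M_{n-1}(P)$, and so contains the image of a connected component of that space.

Induction on $n$, together with the action of the connected group $G$ on linear subspaces, proves the first assertion of Theorem C. The second follows from Le Potier's theorem that $M_2(dm+\chi)$ is irreducible over $\mathbb C$ [LP]. ∎
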